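\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\title{Free energy singularities for metric-graph\\
Gaussian free field percolation in dimensions \(d\ge3\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free energy, that is, the mean number of clusters per vertex,
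of the level set \(\{\phi>a\}\) of the metric-graph Gaussian free field.
We determine its singular part at the critical level \(a=0\), up to
multiplicative constants, on \(\Z^d\) for all \(d\ge3\) and on every other
transient transitive graph. The order depends only on the growth
dimension \(d\). It is
\[
 a^6\log\tfrac1{|a|},\qquad a^4\log\tfrac1{|a|},\qquad |a|^{10/3},\qquad
 |a|^3\bigl(\log\tfrac1{|a|}\bigr)^{-1/2},\qquad |a|^3
\]
for \(d=3,4,5,6\) and \(d>6\), respectively. This establishes the
Sykes--Essam singularity for this model and confirms the value of the
specific heat exponent predicted by scaling theory. The main tool is a
screening inequality, which bounds the density of clusters of large
capacity in terms of the susceptibility of the remaining clusters.
\end{abstract}

\tableofcontents

\section{Introduction}

The order of a phase transition is defined through the singularity of
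its free energy. In percolation the free energy is the mean number of
clusters per vertex, and Sykes and Essam~\cite{SE64} proposed that it is
singular exactly at the critical point. Scaling theory predicts a
singular part of order \(|p-p_c|^{2-\alpha}\). The specific heat exponent
\(\alpha\) should satisfy the Rushbrooke relation
\(\alpha+2\beta+\gamma=2\) and, up to the upper critical dimension, the
hyperscaling relation \(2-\alpha=d\nu\); see~\cite[Chapter~9]{Gri99}.
The singularity is hard to detect, since it lies beneath regular terms
produced by small clusters. For Bernoulli percolation on \(\Z^d\), the
free energy is continuously differentiable~\cite{AKN87} and analytic
away from \(p_c\)~\cite{Kes81,GP20}. It is conjectured to be twice but
not three times differentiable at \(p_c\);
see~\cite[Conjecture~1.13]{Hut20}, and~\cite{Zha03} for the triangular
lattice.

In this paper, we consider the same question for the level sets of the
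Gaussian free field (GFF) on a metric graph. The critical level is zero,
and the sign clusters are the clusters of a Brownian loop
soup~\cite{Lup16}. The two-point function, the percolation probability
and the law of the cluster capacity are
explicit~\cite{Lup16,LW18,DW20,DPR22,DPR23}. In particular, \(\beta=1\).
On \(\Z^d\), the one-arm exponents predicted in~\cite{Wer21} were
obtained in~\cite{CD24,CD25,DPR24}, and cluster volumes were studied
in~\cite{CD24b,DPR24b}. Gao~\cite{Gao26} found the logarithmic correction
to the one-arm probability in dimension six; see also~\cite{RSZ26}.

We focus on the free energy \(\kappa(a)\) at level \(a\), defined
in~\eqref{eq:kappa}. Drewitz, Pr\'evost and Rodriguez~\cite{DPR23}
identified \(|a|^{-2/(d-2)}\) as the natural length scale in low
dimensions. Hyperscaling below dimension six and mean-field theory above
it then predict
\begin{equation}\label{eq:alpha}
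 \alpha=-\frac4{d-2}\quad(3\le d\le6),\qquad \alpha=-1\quad(d\ge6).
\end{equation}
Theorem~\ref{thm:main} proves~\eqref{eq:alpha}, with estimates that are
sharp up to constants. Logarithmic corrections occur at the upper
critical dimension, and also in dimensions three and four. To our
knowledge, the order of the free energy singularity had not previously
been determined for a percolation model with a continuous transition on
\(\Z^3\). Our proof uses the Gaussian structure throughout and does not
apply to Bernoulli percolation. For level sets of the discrete GFF,
regularity of cluster observables in the level is studied
in~\cite{PS21,MM25}.

\paragraph{Notation.}
Let \(\mathcal G=(V,E)\) be a connected, locally finite,
vertex-transitive simple graph on which simple random walk is transient.
Let \(D\) be its degree and fix a vertex \(o\). We write
\(|x|=\dist(o,x)\), \(B(x,r)\) for the ball of vertices of radius \(r\)
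around \(x\), and \(B_r=B(o,r)\). For \(A\subset V\), let \(|A|\) be its
cardinality and let \(A^+\) be the set of vertices within distance one of
\(A\). By the theorems of Gromov, Trofimov and Varopoulos, either
\(|B_r|\asymp r^d\) for an integer \(d\ge3\), or \(|B_r|\) grows faster
than every power of \(r\)~\cite[Section~5]{Woe00}. In the second case we
set \(d=\infty\). We call \(d\) the dimension of \(\mathcal G\).
The symbols \(\lesssim\), \(\gtrsim\) and \(\asymp\) denote bounds up to
positive constants that depend only on \(\mathcal G\).

\subsection{Main results}

The metric graph \(\widetilde{\mathcal G}\) has an interval of length
\(D/2\) in place of each edge. Let \(\phi\) be the GFF on
\(\widetilde{\mathcal G}\), normalized so that its covariance at vertices
is the Green function \(G\) of simple random walk, and put \(g=G(o,o)\).
On \(\{\phi_o>a\}\), let \(\tC^a\) be the closure of the component of
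\(o\) in \(\{\phi>a\}\), and let \(\cC^a=\tC^a\cap V\). With
\(1/\infty=0\), the free energy is
\begin{equation}\label{eq:kappa}
 \kappa(a):=\E\bigl[|\cC^a|^{-1};\,\phi_o>a\bigr].
\end{equation}

Our first result describes its singularity in every dimension.

\begin{theorem}\label{thm:main}
There are constants \(c_0,c_1,c_2>0\) such that, for
\(0<|a|\le\frac12\),
\[
 c_0-c_1a^2+c_2a^4-\kappa(a)\asymp a^6\log(1/|a|)\qquad\text{if }d=3,
\]
and
\[
 \kappa(a)-c_0+c_1a^2\asymp
 \begin{cases}
  a^4\log(1/|a|), & d=4,\\
  |a|^{10/3}, & d=5,\\
  |a|^3(\log(1/|a|))^{-1/2}, & d=6,\\
  |a|^3, & 6<d\le\infty.
 \end{cases}
\]
The function \(\kappa\) is even and is real analytic on
\(\mathbb R\setminus\{0\}\). It belongs to \(C^k(\mathbb R)\) and is not
\(k+1\) times differentiable at zero, where \(k=5\) for \(d=3\), \(k=3\)
for \(d=4,5,6\), and \(k=2\) for \(d>6\).
\end{theorem}

The logarithms for \(d=3,4\) appear because \(2-\alpha\) is an even
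integer, so that the singular term resonates with the regular
expansion; compare~\cite{Weg72}. The logarithm for \(d=6\) comes from the
geometry of the clusters. It makes \(\kappa\) three times differentiable,
although \(\alpha=-1\).

Theorem~\ref{thm:main} follows from a count of critical clusters. For
\(x\in V\), let \(\tC(x)\) be the closure of the component of \(x\) in
\(\{\phi\ne0\}\). Put \(\cC(x)=\tC(x)\cap V\) and
\(Q(x)=\capa(\tC(x))\), and omit the argument when \(x=o\). We write
\(x\lr y\) if \(y\in\cC(x)\). Define
\[
 \rho(t):=\E\bigl[|\cC|^{-1};\,Q>t\bigr],\qquad
 \chi(t):=\E\bigl[|\cC|;\,Q\le t\bigr].
\]
Thus \(\rho(t)\) is the number per vertex of clusters with capacity
greater than \(t\), and \(\chi(t)\) is a truncated susceptibility.

\begin{theorem}\label{thm:density}
For all \(t\ge2\),
\[
 \rho(t)\asymp\frac1{t\,s_d(t)},\qquad \chi(t)\asymp s_d(t),
 \qquad\text{where}\quad
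 s_d(t):=\begin{cases}
  t^{2/(d-2)}, & d=3,4,5,\\
  (t\log t)^{1/2}, & d=6,\\
  t^{1/2}, & 6<d\le\infty.
 \end{cases}
\]
\end{theorem}

By Lemma~\ref{lem:level}, the expectation of \(|\cC^a|\) on the event
that this cluster is finite equals
\(\frac{a^2}4\int_0^\infty\chi(t)e^{-a^2t/2}\,dt\asymp s_d(a^{-2})\).
Hence \(\gamma=\max\{4/(d-2),1\}\), and the Rushbrooke relation holds on
every transient transitive graph. For \(d=3\), the value of \(\gamma\)
was found in~\cite{DPR23}. On \(\Z^d\) with \(d\ne6\), the powers in
Theorem~\ref{thm:density} can also be reached from the one-arm and
crossing estimates of~\cite{CD24,CD25}. On \(\Z^6\), the estimate for
\(\rho\) agrees with the count of macroscopic clusters in a fixed volume
window in~\cite[Theorem~1.2]{Gao26}. Our proof uses no one-arm or
crossing estimate.

\subsection{Proof strategy}

Changing the level from \(0\) to \(a\) reweights a finite cluster by
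\(e^{-a^2Q/2}\), as shown in~\cite{DPR23}. Therefore \(\kappa\) is a
Laplace transform in the variable \(a^2\), and its singularity is
determined by the decay of \(\rho\). The law of \(Q\) is explicit, but it
counts each cluster in proportion to its volume. The main difficulty is
to rule out a large number of clusters with large capacity and small
volume.

\medskip\noindent\textbf{The screening inequality.}
On every unimodular \(\mathcal G\), we prove that
\begin{equation}\label{eq:screening}
 t\,\rho(t)\,\chi(t)\le4D,\qquad t>0.
\end{equation}
Regard the clusters of capacity greater than \(t\) as traps for an
independent random walk. Their capacity per vertex is at least of order
\(t\rho(t)\), so the walk meets new traps at least at this rate on
average. An exponential inequality and a renewal argument show that the
mean trapping time is \(O(1/(t\rho(t)))\). By the BFS--Dynkin
isomorphism, this time bounds \(\chi(t)\). The Cauchy--Schwarz inequality
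gives a converse to~\eqref{eq:screening}, so it remains to estimate
\(\chi\).

\medskip\noindent\textbf{The truncated susceptibility.}
Let \(H(x,y)\) be the probability that an independent walk from \(x\)
hits \(\cC(y)\). An exact identity gives
\[
 \P(o\lr x,\ Q>t)\lesssim t^{-1/2}H(x,o).
\]
Subtracting this from the two-point function bounds \(\chi\) from below.
Inserting it into the variational formula for capacity bounds \(\chi\)
from above. For \(d\le6\), both bounds reduce to an upper estimate on
\begin{equation}\label{eq:M}
 M(r):=\E\capa(\cC\cap B_r).
\end{equation}

\medskip\noindent\textbf{Dimension six.}
Here we need \(M(r)\lesssim r^2(\log r)^{-1/2}\). On \(\Z^6\), this was
proved by Gao~\cite{Gao26}. We give a different proof, which covers all
transitive graphs of dimension six. It takes from~\cite[Section~6]{Gao26}
the bound on three-point functions by hitting probabilities. It also
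uses an idea from Lawler's work on four-dimensional random
walk~\cite[Chapter~3]{Law91}, namely that an escape probability is the
reciprocal of a concentrated sum of Green functions.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelim} recalls the tools and derives the two-point
estimate above. The screening inequality is proved in
Section~\ref{sec:screening}, and both theorems are deduced in
Section~\ref{sec:proofs}. Section~\ref{sec:six} contains the capacity
estimate in dimension six.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random walk and capacity}

Let \(X\) be simple random walk, independent of the field, with
transition probabilities \(p_n\). We write \(\P_x\) for their joint law
when \(X_0=x\), and \(X[m,n]=\{X_m,\dots,X_n\}\). We use the following
standard estimates; see~\cite{HS93} and~\cite[Section~14]{Woe00}.
For every finite \(k\le d\),
\begin{equation}\label{eq:heat}
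 \sup_{x,y}p_n(x,y)\le C_kn^{-k/2},\qquad n\ge1.
\end{equation}
If \(d<\infty\), then for \(r\ge1\),
\begin{equation}\label{eq:green}
 G(x,y)\asymp(1+\dist(x,y))^{2-d},\qquad
 \sup_z\sum_{y\in B_r}G(z,y)\asymp\sum_{y\in B_r}G(o,y)\asymp r^2.
\end{equation}

For a compact set \(K\subset\widetilde{\mathcal G}\) with finitely many
components, let \(h_K(x)\) be the probability that Brownian motion on
\(\widetilde{\mathcal G}\) started at \(x\) hits \(K\). Then
\(h_K=Ge_K\), where the equilibrium measure \(e_K\) is supported on
\(\partial K\) and has total mass \(\capa(K)\); see~\cite{DPR22}.
For a finite set \(A\subset V\) and \(x\in A\), the mass \(e_A(x)\) is the
probability that the walk from \(x\) never returns to \(A\). Capacity is
increasing and subadditive, and its variational formula gives
\begin{equation}\label{eq:energy}
 \frac{|A|^2}{\mathcal E(A)}\le\capa(A)\le|A|,\qquad
 \mathcal E(A):=\sum_{x,y\in A}G(x,y).
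\end{equation}
A walk in \(A^+\) hits \(A\) with probability at least \(1/D\). Also,
Brownian motion started at a vertex cannot reach \(\tC\) without visiting
\(\cC^+\). Hence, at vertices,
\begin{equation}\label{eq:hit-compare}
 h_{A^+}\le Dh_A,\qquad h_{\cC}\le h_{\tC}\le Dh_{\cC}.
\end{equation}
Integrating against the equilibrium measure of a large ball, we obtain
\begin{equation}\label{eq:cap-compare}
 \capa(A^+)\le D\capa(A),\qquad \capa(\cC)\le Q\le D\capa(\cC).
\end{equation}

The graph is unimodular if it satisfies the mass-transport principle,
that is, if \(\sum_xF(o,x)=\sum_xF(x,o)\) for every
automorphism-invariant \(F:V^2\to[0,\infty]\). In that case, every
nonnegative automorphism-equivariant function \(\psi(x)=\psi(x,\phi)\)
satisfies
\begin{equation}\label{eq:mtp}
 \E\psi(o)=\E\Bigl[|\cC|^{-1}\sum_{x\in\cC}\psi(x)\Bigr].
\end{equation}
A transitive graph that is not unimodular is nonamenable. It then has
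\(d=\infty\), and \(G\) is a bounded operator on \(\ell^2(V)\);
see~\cite[Chapters~6 and~8]{LyP16}.

\subsection{Sign clusters and the loop soup}

On a transitive graph, all the sets \(\tC(x)\) are almost surely
compact~\cite[Corollary~1.2]{DPR22}. By~\cite{Lup16}, the field can be
coupled with the Brownian loop soup of intensity \(\frac12\) so that
\(\phi^2/2\) is the occupation field and the sign clusters are the loop
clusters. The same holds in open subsets of \(\widetilde{\mathcal G}\)
with zero boundary values. Moreover,
\begin{equation}\label{eq:two-point}
 \P(x\lr y)=\frac2\pi\arcsin\frac{G(x,y)}g\asymp G(x,y).
\end{equation}
The loop soup is a Poisson process, so it satisfies the FKG
inequality~\cite[Theorem~20.4]{LP18}. Note that \(|\phi_x|\) and
\(\tC(x)\) increase with the loop soup.

For a finite set \(A\subset V\), put \(\tC(A)=\bigcup_{x\in A}\tC(x)\)
and \(\cC(A)=\tC(A)\cap V\). We use the strong Markov property
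of~\cite[Section~3]{Lup16} for \(K=\tC(A)\), and for \(K=\tC^a\) with
\(a\ge0\). Given \(K\) and \(\phi|_K\), the field outside \(K\) is the
harmonic extension of its boundary values plus an independent GFF killed
on \(K\). For \(K=\tC(A)\) the boundary values vanish. The clusters
outside \(K\) are then those formed by the loops of an independent soup
that avoid \(K\). Consequently, for every increasing family
\(\mathcal A\) of sets and every \(x\in V\),
\begin{equation}\label{eq:restriction}
 \P\bigl(x\notin K,\ \tC(x)\in\mathcal A\bigm|K,\phi|_K\bigr)=q(K),
\end{equation}
where \(q\) is nonincreasing in \(K\) and
\(q\le\P(\tC(x)\in\mathcal A)\).

Finally, the BFS--Dynkin isomorphism~\cite{BFS82,Dyn84}, in the form
stated in~\cite[Section~4.1]{Gao26}, says that for \(x,y\in V\) and
measurable \(F\ge0\),
\begin{equation}\label{eq:bfs}
 \E\bigl[|\phi_x\phi_y|F(\phi^2/2);\,x\lr y\bigr]
 =\int\mu^{x,y}(d\omega)\,\E F\bigl(\phi^2/2+\ell(\omega)\bigr).
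\end{equation}
Here \(\mu^{x,y}\) is the Brownian path measure from \(x\) to \(y\), of
total mass \(G(x,y)\), and \(\ell(\omega)\) is the local time field of
\(\omega\). The successive vertices visited by \(\omega\) form a
nearest-neighbor path, which we call its skeleton. Each skeleton of
length \(n\) has mass \(D^{-n}\). Given the skeleton, the local times
\(\xi_0,\dots,\xi_n\) accumulated at its \(n+1\) visits are independent
exponential variables of mean one. We only need the following
consequence of~\eqref{eq:bfs}.

\begin{lemma}\label{lem:path}
For \(x,y,z\in V\) and every decreasing family \(\mathcal A\) of sets,
\begin{align}
 \P\bigl(x\lr y,\ \tC(x)\in\mathcal A\bigr)
 &\le2\sum_{n\ge0}\P_x\bigl(X_n=y,\ \tC(X[0,n])\in\mathcal A\bigr),
 \label{eq:path-decreasing}\\
 \P(x\lr y\lr z)
 &\le2\sum_{n\ge0}
   \P_x\bigl(X_n=y,\ X[0,n]\cap\cC(z)^+\ne\varnothing\bigr).
 \label{eq:path-three}
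\end{align}
\end{lemma}

\begin{proof}
For \(x=y\), the terms with \(n=0\) suffice. For \(x\ne y\),
apply~\eqref{eq:bfs} with \(F\) equal to the indicator of the event on
the left, divided by \(|\phi_x\phi_y|\). After \(\ell(\omega)\) is added,
the denominator is at least \(2\sqrt{\xi_0\xi_n}\).

The new cluster of \(x\) contains \(\tC(v)\) for every vertex \(v\) of
the skeleton, since the local time is positive along every edge crossed.
Also, \(\omega\) stays in the edges incident to its skeleton. Thus the
new cluster can contain \(z\) only if the skeleton meets \(\cC(z)^+\).
In both cases the indicator is bounded by that of the event on the
right, which depends only on the skeleton and the field. It remains to
use \(\E[1/(2\sqrt{\xi_0\xi_n})]=\pi/2\le2\).
\end{proof}

\subsection{Changing the level}

The next lemma is an integrated form of the differential formulas
of~\cite{DPR23}. We include a short proof.

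\begin{lemma}\label{lem:level}
For \(a\in\mathbb R\) and measurable \(F\ge0\),
\[
 \E\bigl[F\bigl(\tC^a,(\phi-a)|_{\tC^a}\bigr);\,
          \phi_o>a,\ |\cC^a|<\infty\bigr]
 =\tfrac12\E\bigl[F\bigl(\tC,|\phi|\,|_{\tC}\bigr)e^{-a^2Q/2}\bigr].
\]
\end{lemma}

\begin{proof}
Let \(\Lambda\) be a large closed ball of \(\widetilde{\mathcal G}\).
By the Cameron--Martin formula, the law of \(\phi-ah_\Lambda\) has density
\[
 \exp\bigl(-a\langle e_\Lambda,\phi\rangle
           -\tfrac12a^2\capa(\Lambda)\bigr)
\]
with respect to that of \(\phi\). Condition on \(K=\tC\) and on
\(\phi|_K\), and suppose that \(K\) lies in the interior of \(\Lambda\).
Then \(\langle e_\Lambda,\phi\rangle\) is a centered Gaussian variable
with variance
\[
 \langle e_\Lambda,G_{K^c}e_\Lambda\rangle
 =\langle e_\Lambda,1-h_K\rangle=\capa(\Lambda)-\capa(K),
\]
where \(G_{K^c}\) is the Green function killed on \(K\). The conditional
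expectation of the density is therefore \(e^{-a^2Q/2}\). Since
\(h_\Lambda=1\) on \(\Lambda\), this and the symmetry of \(\phi\) prove
the identity for clusters in the interior of \(\Lambda\). Now let
\(\Lambda\) increase to \(\widetilde{\mathcal G}\).
\end{proof}

Taking \(F=1\) and \(a\ge0\) gives \(\E e^{-a^2Q/2}=\P(|\phi_o|>a)\).
In polar coordinates, the right side is
\(\E\exp(-a^2/(2g\sin^2U))\) with \(U\) uniform on \((0,\pi/2)\).
This recovers the known law of \(Q\)~\cite{LW18,DPR22},
\begin{equation}\label{eq:lawQ}
 \P(Q>t)=\frac2\pi\arcsin\frac1{\sqrt{gt}},\qquad t\ge1/g.
\end{equation}

Recall that \(H(x,y)=\E h_{\cC(y)}(x)\) and that \(M\) is defined
in~\eqref{eq:M}.

\begin{lemma}\label{lem:H}
For \(x\in V\) and \(t\ge1\),
\begin{equation}\label{eq:large-two-point}
 \P(o\lr x,\ Q>t)\lesssim t^{-1/2}H(x,o).
\end{equation}
If \(d<\infty\), then for \(r\ge1\),
\begin{equation}\label{eq:H-sum}
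 \sum_{x\in B_r}H(x,o)\lesssim r^2\sum_{i\ge0}2^{-(d-2)i}M(2^{i+1}r).
\end{equation}
\end{lemma}

\begin{proof}
Let \(a\ge0\). On \(\{\phi_o>a\}\), the set \(K=\tC^a\) is compact and
\(\phi=a\) on \(\partial K\). The conditional mean of \(\phi_x\) given
\(K\) and \(\phi|_K\) is therefore
\((\phi_x-a)\ind_{\{x\in K\}}+ah_K(x)\). By Lemma~\ref{lem:level},
\[
 \E\bigl[\bigl(|\phi_x|\ind_{\{o\lr x\}}+ah_{\tC}(x)\bigr)
          e^{-a^2Q/2}\bigr]
 =2\E[\phi_x;\,\phi_o>a]
 =\sqrt{\frac2{\pi g}}\,G(o,x)\,e^{-a^2/(2g)}.
\]
Subtract this identity from the same identity at \(a=0\). Using
\eqref{eq:hit-compare} and \(G(o,x)\le gH(x,o)\), we obtain
\[
 \E\bigl[|\phi_x|(1-e^{-a^2Q/2});\,o\lr x\bigr]\lesssim aH(x,o),
 \qquad0\le a\le1.
\]
Taking \(a=t^{-1/2}\) and removing the factor \(|\phi_x|\) by the FKG
inequality proves~\eqref{eq:large-two-point}.

Next, split \(\cC\) into \(A_0=\cC\cap B_{2r}\) and
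\(A_i=\cC\cap(B_{2^{i+1}r}\setminus B_{2^ir})\) for \(i\ge1\).
By~\eqref{eq:green},
\[
 \sum_{x\in B_r}h_{A_i}(x)
 =\sum_{v\in A_i}e_{A_i}(v)\sum_{x\in B_r}G(x,v)
 \lesssim r^22^{-(d-2)i}\capa(A_i).
\]
Summing over \(i\) and taking expectations proves~\eqref{eq:H-sum}.
\end{proof}

\section{The screening inequality}\label{sec:screening}

Fix \(t>0\), and call a cluster \(\tC(x)\) large if \(Q(x)>t\).
For a finite set \(A\subset V\), let \(f(A)\) be the expected number of
distinct large clusters that meet \(A\). The function \(f\) is
increasing, subadditive and automorphism-invariant, and it is at most one
on singletons.

\subsection{Avoiding large clusters}

The following bound adapts the proof of Janson's inequality by Boppana
and Spencer~\cite{BS89}.

\begin{lemma}\label{lem:avoid}
For every finite \(A\subset V\), the probability that no large cluster
meets \(A\) is at most \(e^{-f(A)}\).
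\end{lemma}

\begin{proof}
Write \(A=\{x_1,\dots,x_m\}\) and \(K_i=\tC(\{x_1,\dots,x_i\})\).
Let \(F_i\) be the event that \(Q(x_j)\le t\) for all \(j\le i\), and let
\(E_i=\{x_i\notin K_{i-1},\ Q(x_i)>t\}\). Counting each large cluster at
its first vertex in \(A\) gives \(f(A)=\sum_i\P(E_i)\). Moreover,
\(F_i=F_{i-1}\setminus E_i\).

By~\eqref{eq:restriction}, the conditional probability of \(E_i\) given
\(K_{i-1}\) and the field on it is a nonincreasing function
\(q_i(K_{i-1})\). Both \(q_i(K_{i-1})\) and \(\ind_{F_{i-1}}\) decrease
with the loop soup. The FKG inequality gives
\[
 \P(E_i\cap F_{i-1})=\E\bigl[q_i(K_{i-1});\,F_{i-1}\bigr]
 \ge\P(E_i)\P(F_{i-1}).
\]
Hence \(\P(F_m)\le\prod_i(1-\P(E_i))\le e^{-f(A)}\).
\end{proof}

We now take \(A\) to be the range of the walk. Set
\(\Gamma:=\E[e_{\cC}(o);\,Q>t]\).

\begin{lemma}\label{lem:trap}
If \(\Gamma>0\), then
\[
 \sum_{n\ge0}\P_o\bigl(X[0,n]\text{ meets no large cluster}\bigr)
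 \le\frac2\Gamma.
\]
\end{lemma}

\begin{proof}
Put \(f_n=f(X[0,n-1])\) for \(n\ge1\). By transitivity and the Markov
property, \(\Gamma\) is the probability that \(X_i\) lies in a large
cluster which the walk never visits again. Distinct such times
correspond to distinct clusters. Therefore
\begin{equation}\label{eq:f-linear}
 \E_of_n\ge n\Gamma.
\end{equation}

Fix \(\lambda>0\) and let \(\tau_\lambda=\inf\{n\ge1:f_n>\lambda\}\).
Cut off the piece \(X_0,\dots,X_{\tau_\lambda-1}\), and repeat the
construction from \(X_{\tau_\lambda}\). By the strong Markov property and
the invariance of \(f\), the cutting times form a renewal process,
possibly terminating. The value of \(f\) on each piece is at most
\(\lambda+1\). If \(N_n\) pieces are needed to cover the first \(n\)
positions, subadditivity gives \(f_n\le(\lambda+1)N_n\). By the
elementary renewal theorem, \(\E_oN_n/n\to1/\E_o\tau_\lambda\), with limit
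zero when the mean is infinite. Comparing with~\eqref{eq:f-linear}, we
obtain \(\E_o\tau_\lambda\le(\lambda+1)/\Gamma\).

By Lemma~\ref{lem:avoid}, applied conditionally on the walk, the sum in
the statement is at most
\[
 \sum_{n\ge1}\E_oe^{-f_n}
 =\int_0^\infty e^{-\lambda}\sum_{n\ge1}\P_o(f_n\le\lambda)\,d\lambda
 \le\int_0^\infty e^{-\lambda}\,\E_o\tau_\lambda\,d\lambda
 \le\frac2\Gamma.\qedhere
\]
\end{proof}

\subsection{Cluster density and susceptibility}

Write \(\chi^\circ(t):=\chi(4t)-\chi(t)=\E[|\cC|;\,t<Q\le4t]\).

\begin{proposition}[Screening inequality]\label{prop:screening}
Suppose that \(\mathcal G\) is unimodular.
Then~\eqref{eq:screening} holds, and
\begin{equation}\label{eq:converse}
 t\,\rho(t)\,\chi^\circ(t)\ge\frac1{\pi^2g},\qquad t\ge1.
\end{equation}
In particular, \(\chi\) is finite and \(\chi(4t)\lesssim\chi^\circ(t)\)
for \(t\ge1\).
\end{proposition}

\begin{proof}
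By~\eqref{eq:mtp}, \eqref{eq:cap-compare} and~\eqref{eq:lawQ},
\[
 \Gamma=\E\Bigl[\frac{\capa(\cC)}{|\cC|};\,Q>t\Bigr]
 \ge\frac{t\rho(t)}D>0.
\]
Apply~\eqref{eq:path-decreasing} to the family of sets of capacity at
most \(t\), with \(x=o\), and sum over \(y\). Lemma~\ref{lem:trap} then
gives \(\chi(t)\le4/\Gamma\), which proves~\eqref{eq:screening}.

By~\eqref{eq:lawQ} and the Cauchy--Schwarz inequality,
\[
 \frac1{\pi^2gt}\le\P(t<Q\le4t)^2\le\rho(t)\chi^\circ(t).
\]
This is~\eqref{eq:converse}. Together, the two inequalities give
\(\chi(t)\le4\pi^2gD\,\chi^\circ(t)\), and the last assertion follows.
\end{proof}

\section{The singularity of the free energy}\label{sec:proofs}

We first prove Theorem~\ref{thm:density}, using a capacity estimate
whose six-dimensional case is deferred to Section~\ref{sec:six}. We then
deduce Theorem~\ref{thm:main}.

\subsection{The density of large clusters}

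Set \(m_d(r)=r^{(d-2)/2}\) for \(d=3,4,5\), and
\(m_6(r)=r^2(\log(2+r))^{-1/2}\).

\begin{proposition}\label{prop:M}
For \(3\le d\le6\) and \(r\ge1\), we have \(M(r)\lesssim m_d(r)\).
\end{proposition}

\begin{proof}[Proof for \(d=3,4,5\)]
Since \(1=\sum_vG(o,v)e_{B_r}(v)\), we have
\(\capa(B_r)\lesssim r^{d-2}\). By~\eqref{eq:lawQ}, it follows that
\(M(r)\le\E[Q\wedge\capa(B_r)]\lesssim r^{(d-2)/2}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
If \(\mathcal G\) is not unimodular, then
\(\mathcal E(A)\lesssim|A|\) for all finite \(A\). Hence
\(Q\asymp|\cC|\) by~\eqref{eq:energy} and~\eqref{eq:cap-compare}, and the
theorem follows from~\eqref{eq:lawQ}. We may therefore assume
unimodularity. By Proposition~\ref{prop:screening}, it suffices to prove,
for large \(t\), that
\begin{equation}\label{eq:goal}
 \chi(t)\gtrsim s_d(t),\qquad\chi^\circ(t)\lesssim s_d(t).
\end{equation}
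On \(\{Q\le4t\}\), we have \(|\cC|\le4t\,\mathcal E(\cC)/|\cC|\)
by~\eqref{eq:energy}. Thus~\eqref{eq:mtp} gives
\begin{equation}\label{eq:chi-energy}
 \chi^\circ(t)\le4t\sum_xG(o,x)\,\P(o\lr x,\ t<Q\le4t).
\end{equation}

\smallskip\noindent\textbf{Case 1.} \(d>6\).
The first bound in~\eqref{eq:goal} follows from \(|\cC|\ge Q/D\)
and~\eqref{eq:lawQ}. For the second, a union bound
and~\eqref{eq:two-point} give \(H(x,o)\lesssim\sum_yG(x,y)G(y,o)\).
By~\eqref{eq:chi-energy}, \eqref{eq:large-two-point}
and~\eqref{eq:heat} with \(k=7\),
\[
 \chi^\circ(t)\lesssim\sqrt t\sum_{x,y}G(o,x)G(x,y)G(y,o)
 =\sqrt t\sum_{n\ge0}\binom{n+2}2p_n(o,o)\lesssim\sqrt t.
\]

\smallskip\noindent\textbf{Case 2.} \(3\le d\le6\).
Since \(m_d(2^ir)\le2^{(d-2)i/2}m_d(r)\), Lemma~\ref{lem:H} and
Proposition~\ref{prop:M} give
\begin{equation}\label{eq:large-volume}
 \E\bigl[|\cC\cap B_r|;\,Q>t\bigr]\lesssim t^{-1/2}r^2m_d(r).
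\end{equation}
On the other hand, \(\E|\cC\cap B_r|\gtrsim r^2\)
by~\eqref{eq:two-point} and~\eqref{eq:green}. Therefore
\[
 \chi(t)\ge r^2\bigl(c-Ct^{-1/2}m_d(r)\bigr).
\]
For \(r=\varepsilon\sqrt{s_d(t)}\) with \(\varepsilon\in(0,1)\) fixed, we
have \(m_d(r)\lesssim\sqrt{\varepsilon t}\) once \(t\) is large. Taking
\(\varepsilon\) small proves the first bound in~\eqref{eq:goal}.

For the second, split the sum in~\eqref{eq:chi-energy} at distance
\(R=Lt^{1/(d-2)}\), where \(L\ge1\). Applying~\eqref{eq:large-volume} on
dyadic scales inside \(B_R\), and~\eqref{eq:green} outside, we obtain
\[
 \chi^\circ(t)\le C\sqrt t\sum_{1\le2^j\le2R}2^{(4-d)j}m_d(2^j)
                  +CL^{2-d}\chi(4t).
\]
By Proposition~\ref{prop:screening}, we can fix \(L\) so that the last
term is at most \(\chi^\circ(t)/2<\infty\). For \(d\le5\), the remaining
sum has order \(R^{(6-d)/2}\), so
\(\chi^\circ(t)\lesssim t^{2/(d-2)}\). For \(d=6\), it has order
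\(\sum_{1\le2^j\le2R}(j+1)^{-1/2}\asymp\sqrt{\log t}\). This
proves~\eqref{eq:goal}.
\end{proof}

\subsection{Expansion at the critical level}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(\mathfrak n(dt)=\E[|\cC|^{-1};\,Q\in dt]\). This is a finite
measure with tail \(\rho\). By Lemma~\ref{lem:level},
\begin{equation}\label{eq:laplace}
 \kappa(a)=\frac12\int_0^\infty e^{-a^2t/2}\,\mathfrak n(dt).
\end{equation}
Hence \(\kappa\) is even and extends holomorphically to
\(\{\operatorname{Re}a^2>0\}\).

Put \(m=2\) for \(d=3\) and \(m=1\) for \(d\ge4\). By
Theorem~\ref{thm:density}, the positive numbers
\(c_j=(2^{j+1}j!)^{-1}\int t^j\,\mathfrak n(dt)\) are finite for
\(j\le m\). Define
\[
 \sigma(a):=(-1)^{m+1}\Bigl(\kappa(a)-\sum_{j=0}^m(-1)^jc_ja^{2j}\Bigr).
\]
For \(u>0\), Taylor's formula gives
\((-1)^{m+1}\bigl(e^{-u}-\sum_{j\le m}(-u)^j/j!\bigr)
\asymp u^{m+1}\wedge u^m\).
Substituting this into~\eqref{eq:laplace} and using Tonelli's theorem, we
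obtain
\[
 \sigma(a)\asymp a^{2m+2}\int_0^{a^{-2}}t^m\rho(t)\,dt
               +a^{2m}\int_{a^{-2}}^\infty t^{m-1}\rho(t)\,dt.
\]
By Theorem~\ref{thm:density}, \(\rho(t)\) has order \(t^{-3}\),
\(t^{-2}\), \(t^{-5/3}\), \(t^{-3/2}(\log t)^{-1/2}\) and \(t^{-3/2}\) in
the five cases. Evaluating the integrals gives the stated estimates.

The \(k\)-th derivative of \(e^{-a^2t/2}\) in \(a\) is bounded by a
constant multiple of \(t^{k/2}\). Dominated convergence therefore shows
that \(\kappa\) is \(C^5\) for \(d=3\), \(C^3\) for \(d=4,5\), and
\(C^2\) for \(d\ge6\). For \(d=6\), we also use that the third derivative
is \(O(|a|t^2e^{-a^2t/4})\). For \(a\ne0\), this gives
\[
 |\kappa'''(a)|\lesssim|a|+\sum_{i\ge1}i^{-1/2}\,
                       |a|2^{i/2}e^{-a^22^i/4}.
\]
The numbers \(|a|2^{i/2}e^{-a^22^i/4}\) have bounded sum, and each tends
to zero with \(a\). Hence \(\kappa'''(a)\to0\), and \(\kappa\in C^3\).

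Finally, let \(k\) be as in the theorem, and suppose that \(\kappa\) is
\(k+1\) times differentiable at zero. Since \(\sigma\) is even and
\(\sigma(a)=o(a^{2m})\), Taylor's theorem gives \(\sigma(a)=O(a^{2m+2})\)
for \(d\le6\) and \(\sigma(a)=o(|a|^3)\) for \(d>6\). Both conclusions
contradict the estimates just proved.
\end{proof}

\section{Mean capacity in dimension six}\label{sec:six}

It remains to prove Proposition~\ref{prop:M} for \(d=6\). The graph is
then unimodular. Define
\[
 b_j:=4^{-j}M(2^j),\qquad S_k:=\sum_{j=0}^kb_j.
\]
We will show that \(S_k\gtrsim\sqrt k\), and then that
\(M(r)\lesssim r^2/S_k\) for some \(k\asymp\log r\).

Since \(M(r)\le\E|\cC\cap B_r|\lesssim r^2\), the \(b_j\) are bounded.
Also \(b_0\ge1/g\). Consequently,
\begin{equation}\label{eq:S}
 S_{k+i}\lesssim(1+i)S_k,\qquad
 \sum_{j=0}^{k+1}\sum_{i\ge0}4^{-i}b_{i+j+2}\lesssim S_k.
\end{equation}

\subsection{Three-point sums}

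\begin{lemma}\label{lem:S-lower}
For every \(k\ge1\), we have \(S_k\gtrsim\sqrt k\).
\end{lemma}

\begin{proof}
Let \(r=2^k\). Exchanging the roles of \(o\) and one summation vertex by
mass transport, we have
\[
 \E\,\mathcal E(\cC\cap B_r)
 \le\sum_{y\in B_{2r}}G(o,y)\sum_{z\in B_r}\P(o\lr z\lr y).
\]
Apply~\eqref{eq:path-three} to the walk from \(o\) to \(z\). By the
strong Markov property at its first visit to \(\cC(y)^+\), together
with~\eqref{eq:green} and~\eqref{eq:hit-compare}, the inner sum is
\(O(r^2H(o,y))\). Mass transport replaces \(H(o,y)\) by \(H(y,o)\) in the
outer sum. Using~\eqref{eq:H-sum} on dyadic scales and
then~\eqref{eq:S}, we get
\[
 \E\,\mathcal E(\cC\cap B_r)
 \lesssim r^2\sum_{j=0}^{k+1}4^{-j}\sum_{i\ge0}2^{-4i}M(2^{i+j+1})
 \lesssim r^2S_k.
\]
By~\eqref{eq:energy} and the Cauchy--Schwarz inequality,
\[
 r^4\lesssim\bigl(\E|\cC\cap B_r|\bigr)^2
 \le M(r)\,\E\,\mathcal E(\cC\cap B_r)\lesssim r^4b_kS_k.
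\]
Thus \(S_k^2-S_{k-1}^2\ge b_kS_k\gtrsim1\). Summing over \(k\) proves the
lemma.
\end{proof}

The next sum will control a variance.

\begin{lemma}\label{lem:three}
For every \(k\ge0\),
\[
 \sum_{x\in B_{2^k}}\sum_{y,z\in V}G(o,x)G(o,y)G(o,z)\,\P(x\lr y\lr z)
 \lesssim S_k.
\]
\end{lemma}

\begin{proof}
Let \(z\) now denote a vertex of the triple that is nearest to \(o\). By
symmetry, the sum is at most \(3\sum_{z\in B_{2^k}}G(o,z)I(z)\), where
\[
 I(z):=\sum_{|x|,|y|\ge|z|}G(o,x)G(o,y)\,\P(x\lr y\lr z).
\]
Fix \(z\) and put \(l=1+|z|\). By~\eqref{eq:green},
\begin{equation}\label{eq:u}
 u(v):=\sum_{|x|\ge|z|}G(o,x)G(x,v)\lesssim(l+|v|)^{-2}.
\end{equation}
Indeed, put \(s=l+|v|\). The ball \(B(v,s/2)\), the rest of \(B_{2s}\),
and the complement of \(B_{2s}\) each contribute \(O(s^{-2})\).

Partition \(\cC(z)^+\) into the sets
\(A_i=\{v\in\cC(z)^+:2^il\le l+|v|<2^{i+1}l\}\), \(i\ge0\).
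By~\eqref{eq:cap-compare}, we have \(\E\capa(A_i)\le DM(2^{i+1}l)\).
Apply~\eqref{eq:path-three}, stop the walk when it first visits
\(\cC(z)^+\), and sum over \(y\) using~\eqref{eq:u}. This gives
\[
 I(z)\lesssim\sum_{i\ge0}(2^il)^{-2}\,
        \E\sum_{|x|\ge|z|}G(o,x)h_{A_i}(x)
 =\sum_{i\ge0}(2^il)^{-2}\,\E\sum_{v\in A_i}e_{A_i}(v)u(v).
\]
Using~\eqref{eq:u} again, we obtain
\(I(z)\lesssim\sum_i(2^il)^{-4}M(2^{i+1}l)\). The sum of \(G(o,z)\) over
\(2^j\le1+|z|<2^{j+1}\) is \(O(4^j)\). These vertices therefore
contribute \(O(\sum_i4^{-i}b_{i+j+2})\), and~\eqref{eq:S} completes the
proof.
\end{proof}

\subsection{Concentration along a random walk}

We next show that the clusters visited by a random walk create a large
potential at its starting point.

\begin{lemma}\label{lem:concentration}
There are \(c_*>0\) and an integer \(L\ge4\) such that, for every
\(k\ge0\) and \(R=2L2^k\), the random variable
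\[
 W:=\sum_{y\in\cC(X[0,R^2])\cap B_R}G(o,y)
\]
satisfies \(\P_o(W\le c_*S_k)\lesssim1/S_k\).
\end{lemma}

\begin{proof}
Set \(T_0=0\) and, for \(0\le j\le k\),
\[
 T_{j+1}=\min\bigl\{n\ge T_j:\dist(X_{T_j},X_n)\ge L2^j
                \text{ or }n-T_j\ge(L2^j)^2\bigr\}.
\]
We call \(X[T_j,T_{j+1}]\) the \(j\)-th block, and define
\[
 Y_j:=2^{-4j}\bigl|\cC(X[T_j,T_{j+1}])\cap B(X_{T_j},2^j)\bigr|,
 \qquad Y:=\sum_{j=0}^kY_j.
\]
We have \(T_{k+1}\le R^2\), and every \(y\in B(X_{T_j},2^j)\) satisfies
\(1+|y|\le2L2^j\). Once \(L\) is fixed, it follows that
\begin{equation}\label{eq:weights}
 \sum_{j=0}^k2^{-4j}\ind_{\{y\in B(X_{T_j},2^j)\}}
 \lesssim G(o,y)\ind_{\{y\in B_R\}}.
\end{equation}
In particular, \(Y\lesssim W\).

\medskip\noindent\textbf{Step 1: The mean.}
Put \(l=2^j\) and let \(A\subset B_{2l}\). By~\eqref{eq:green}, a walk
from \(o\) hits \(A\) with probability at least \(cl^{-4}\capa(A)\).
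The probability that it visits \(A\) after reaching distance \(Ll\) is at
most \(C(Ll)^{-4}\capa(A)\). By the last-exit decomposition
and~\eqref{eq:heat}, the probability that it visits \(A\) after time
\((Ll)^2\) is at most
\[
 \sum_{n\ge(Ll)^2}\sum_{v\in A}p_n(o,v)e_A(v)\le C(Ll)^{-4}\capa(A).
\]
Here \(c\) and \(C\) do not depend on \(L\ge4\). Fix \(L\) so large that
\(2CL^{-4}\le c/2\). A \(j\)-th block started at \(o\) then hits \(A\)
with probability at least \(\frac c2l^{-4}\capa(A)\). Apply this to
\(A=\cC(y)\cap B(y,l)\) for each \(y\in B_l\). By transitivity,
\[
 \E_oY_j\gtrsim l^{-4}\,|B_l|\,l^{-4}M(l)\asymp b_j.
\]
Hence \(\E_oY\gtrsim S_k\).

\medskip\noindent\textbf{Step 2: The variance.}
The variable \(\E_o[Y_j\mid X]\) is an automorphism-invariant function of
the path followed in the \(j\)-th block. These variables are therefore
independent. They are uniformly bounded, since~\eqref{eq:two-point}
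and~\eqref{eq:green} give
\[
 \E_o[Y_j\mid X]\lesssim2^{-4j}\sum_{n=T_j}^{T_{j+1}}
        \sum_{y\in B(X_{T_j},2^j)}G(X_n,y)\lesssim1.
\]
It follows that \(\Var(\E_o[Y\mid X])\lesssim\E_oY\).

Given \(X\), the variable \(Y\) is a weighted sum of the indicators of
the events \(E_{j,y}\) that \(\cC(y)\) meets the \(j\)-th block.
By~\eqref{eq:restriction} with \(K=\tC(y)\),
\[
 \P_o\bigl(E_{j,y}\cap E_{j',y'},\ y'\notin\cC(y)\bigm|X\bigr)
 \le\P_o(E_{j,y}\mid X)\,\P_o(E_{j',y'}\mid X).
\]
The conditional covariance of two such indicators is thus at most the
conditional probability that \(y\lr y'\) and the walk hits \(\cC(y)\).
We use~\eqref{eq:weights}, take a union bound over the vertex \(v\) that
is hit, and average over the walk. By Lemma~\ref{lem:three}
and~\eqref{eq:S},
\[
 \E_o\Var(Y\mid X)\lesssim\sum_{y,y'\in B_R}\sum_{v\in V}
       G(o,y)G(o,y')G(o,v)\,\P(y\lr y'\lr v)\lesssim S_k.
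\]
Together with Step~1, these bounds give \(\Var Y\lesssim\E_oY\).
Chebyshev's inequality now yields
\(\P_o(Y\le\frac12\E_oY)\lesssim1/S_k\). Since \(Y\lesssim W\), the lemma
follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:M} for \(d=6\)]
We may assume that \(r\) is large. Choose \(k\) so that \(R=2L2^k\) lies
in \((\sqrt r/2,\sqrt r]\). Then \(k\asymp\log r\). Call a vertex \(x\)
rich if
\[
 \sum_{y\in\cC(x)\cap B(x,R)}G(x,y)>c_*S_k.
\]
Let \(A\) be the set of rich vertices of \(\cC\cap B_r\), and let \(A'\)
be the set of its other vertices. Since \(Ge_A\le1\),
\[
 c_*S_k\capa(A)\le\sum_{y\in\cC\cap B_{2r}}\sum_{x\in A}G(y,x)e_A(x)
 \le|\cC\cap B_{2r}|.
\]
Hence \(\E\capa(A)\lesssim r^2/S_k\).

For \(A'\), mass transport gives
\[
 \E\capa(A')\le\E|A'|=\sum_{z\in B_r}\P(o\lr z,\ o\text{ is not rich}).
\]
Not being rich is a decreasing property of the cluster,
so~\eqref{eq:path-decreasing} applies. The terms with \(n<R^2\)
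contribute at most \(2R^2\). For \(n\ge R^2\), the event on the right
of~\eqref{eq:path-decreasing} implies \(W\le c_*S_k\). By the Markov
property at time \(R^2\), \eqref{eq:green} and
Lemma~\ref{lem:concentration},
\[
 \E\capa(A')\lesssim R^2+r^2\,\P_o(W\le c_*S_k)\lesssim r+\frac{r^2}{S_k}.
\]
Subadditivity of capacity and Lemma~\ref{lem:S-lower} now give
\(M(r)\lesssim r+r^2/S_k\lesssim r^2(\log r)^{-1/2}\). This completes the
proof of the proposition, and hence of Theorems~\ref{thm:main}
and~\ref{thm:density}.
\end{proof}

\end{document}
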